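\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\Pt}{\widetilde P}
\newcommand{\Ws}{W^{\mathrm s}}
\newcommand{\Wu}{W^{\mathrm u}}
\newcommand{\cyc}{\langle g\rangle}

\title{Knot types of periodic orbits in Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that freely homotopic periodic orbits of an Anosov or pseudo-Anosov flow with orientable foliations, on a closed orientable 3-manifold, are isotopic. This was known for $\R$-covered Anosov flows. For arbitrary foliations we give a necessary and sufficient condition for isotopy, which settles a question of Foulon for all such flows. The condition can fail: we construct a flow on a hyperbolic manifold with infinitely many freely homotopic orbits, no two of which are isotopic. We also prove that the knot types of the periodic orbits determine a transitive Anosov flow up to isotopic equivalence, although their homotopy classes are known not to.
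\end{abstract}

\maketitle

\section{Introduction}

The periodic orbits of an Anosov flow on a closed 3-manifold form an infinite collection of disjoint knots. Their free homotopy classes have been studied at length, and they come close to determining the flow \cite{BFrM,BFeM}. Much less is known about their isotopy classes.

In an algebraic flow, each free homotopy class contains boundedly many orbits. Fenley \cite{Fe94} found flows on hyperbolic manifolds in which every periodic orbit is freely homotopic to infinitely many others, and Foulon asked whether these orbits are different as knots (see \cite{BaF}). Barthelm\'e and Fenley \cite[Theorem A]{BaF} proved that they are isotopic, under two hypotheses: the flow is skewed $\R$-covered, and its stable foliation is transversely orientable. Their proof relies on the universal circle of that foliation. To our knowledge, the question has remained open when either hypothesis is dropped. Our main result removes the first one, and allows singular orbits.

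\begin{theorem}\label{thm:orientable}
Let $\phi$ be an Anosov or pseudo-Anosov flow with orientable foliations on a closed orientable 3-manifold. Then any two freely homotopic periodic orbits of $\phi$ are isotopic.
\end{theorem}

Here and below knots are unoriented, and periodic orbits are traversed once. The flow need not be transitive, and the manifold may be toroidal.

This is a special case of a criterion that needs no hypothesis on the foliations. A free homotopy between periodic orbits is recorded in the orbit space by a \emph{connecting chain} of lozenges (cf. Section \ref{sec:prelim}). We call a lozenge $L$ \emph{twisted} if it has a corner $c$ such that $hc\in L$ and $c\in hL$ for some element $h$ of the fundamental group.

\begin{theorem}\label{thm:criterion}
Let $\phi$ be an Anosov or pseudo-Anosov flow on a closed orientable 3-manifold. Two distinct periodic orbits of $\phi$ are isotopic if and only if they have a connecting chain in which no lozenge is twisted.
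\end{theorem}

In Section \ref{sec:two} we compare the orbits of two different flows. Two flows are \emph{isotopically equivalent} if a homeomorphism isotopic to the identity takes the unoriented orbits of one to those of the other. Barthelm\'e, Frankel and Mann \cite{BFrM} classified transitive flows by the free homotopy classes of their periodic orbits, together with finitely many additional signs. Barthelm\'e, Fenley and Mann \cite{BFeM} showed that the signs cannot be omitted, since there can be $2^k$ inequivalent flows with the same homotopy classes. Starting from their classification, we show that knot types need no supplement.

\begin{theorem}\label{thm:complete}
Let $\phi$ and $\phi'$ be Anosov flows on a closed orientable 3-manifold, with $\phi$ transitive. They are isotopically equivalent if and only if their periodic orbits realize the same set of knot types.
\end{theorem}

In Section \ref{sec:example} we show that the second hypothesis of Barthelm\'e and Fenley cannot be removed, even in the original setting of Foulon's question.

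\begin{theorem}\label{thm:example}
There is an $\R$-covered Anosov flow on a closed orientable hyperbolic 3-manifold with infinitely many freely homotopic periodic orbits, no two of which are isotopic.
\end{theorem}

Our starting point is the proof by Fenley, Pinsky and Shannon \cite{FPS} that filling orbits have hyperbolic complements. They turn homotopies into isotopies by sliding an orbit along a half of its weak stable leaf, and they control its roots in the fundamental group by following a chain of lozenges. We use both ideas. The new step, in Section \ref{sec:sliding}, is to pass from the half-leaf of one orbit to the half-leaf of another along strong unstable arcs \emph{of constant length}. A curve moving in this way can only meet itself head-on. In Section \ref{sec:crossings} we show that such crossings cannot be avoided. The count we use there is the self-linking invariant of Kirk--Livingston \cite{KL} and Schneiderman \cite{Sch}, taken one double coset at a time.

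\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a closed, connected, orientable 3-manifold, $\Gamma=\pi_1(M)$, and $\Mt$ is the universal cover. Isotopies of knots are ambient isotopies.

A \emph{pseudo-Anosov flow} $\phi$ is Anosov away from a finite, possibly empty, set of singular periodic orbits with at least three prongs. We use the smooth definition, as in \cite{FM}. Thus the weak unstable leaves are foliated by strong unstable leaves, which are permuted by the flow. In $\Mt$, each strong leaf meets each orbit of its weak leaf once. There are $A,B>0$ such that
\[
\operatorname{length}(\phi^t\sigma)\geq Ae^{Bt}\operatorname{length}(\sigma)
\]
for every strong unstable arc $\sigma$ and every $t\geq 0$. Choose $T$ with $Ae^{BT}>1$. From now on we measure strong unstable arcs by
\[
|\sigma|=\int_0^T\operatorname{length}(\phi^t\sigma)\,dt .
\]
This is continuous and additive, and $t\mapsto|\phi^t\sigma|$ is an increasing homeomorphism from $\R$ to $(0,\infty)$.

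The \emph{orbit space} $\O$ is the set of orbits of the lifted flow. The weak foliations descend to it, and we write $\Ws(p)$ and $\Wu(p)$ for the leaves through $p\in\O$. We draw stable leaves vertically and unstable leaves horizontally. The foliations are \emph{orientable} if the leaves in $\O$ have a $\Gamma$-invariant continuous orientation away from the singular points. The following facts are standard \cite{Bar,Fe94,FM,BM}.
\begin{enumerate}
\item[(O1)] $\O$ is a plane and $\Mt\cong\O\times\R$. The group $\Gamma$ is torsion free, and acts on $\O$ preserving its orientation and both foliations.
\item[(O2)] A stable leaf and an unstable leaf have at most one common point.
\item[(O3)] The stabilizer of $p\in\O$ is infinite cyclic if $p$ is a lift of a periodic orbit, and trivial otherwise. In the first case we call $p$ \emph{periodic}. A leaf contains at most one periodic point.
\end{enumerate}

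\begin{definition}\label{def:lozenge}
Consider a proper embedding of $[0,1]^2\setminus\{(1,0),(0,1)\}$ in $\O$ that takes vertical segments into stable leaves, horizontal segments into unstable leaves, and each of the four open edges onto a half-leaf. The image $L$ of $(0,1)^2$ is a \emph{lozenge}. The four half-leaves are its \emph{sides}, and the images of $(0,0)$ and $(1,1)$ are its \emph{corners}. A \emph{chain} from $a_0$ to $a_m$ is a sequence of lozenges $L_1,\dots,L_m$, where $L_i$ has corners $a_{i-1}$ and $a_i$, and the points $a_i$ are distinct.
\end{definition}

A lozenge is determined by its two sides at either corner.

\begin{theorem}[Fenley \cite{Fe95,Fe99}]\label{thm:fenley}
If a nontrivial $g\in\Gamma$ fixes two distinct points of $\O$, then they are joined by a chain whose lozenges and corners are all fixed by $g$.
\end{theorem}

Let $\alpha\neq\beta$ be periodic orbits. A \emph{connecting chain} for them is a chain from a lift of $\alpha$ to a lift of $\beta$ whose lozenges and corners are fixed by an element $g$ that generates the stabilizers of both ends. Two periodic orbits are freely homotopic exactly when they have lifts with the same stabilizer. By Theorem \ref{thm:fenley}, this happens exactly when they have a connecting chain.

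\begin{lemma}\label{lem:chain}
In a connecting chain:
\begin{enumerate}
\item[(a)] the stabilizer of every side is $\cyc$;
\item[(b)] the leaves through distinct corners are disjoint, and none of them meets a lozenge of the chain;
\item[(c)] the lozenges are pairwise disjoint, and they contain no point fixed by a nontrivial power of $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) we argue as in \cite[Lemma 4.5]{FPS}. An element preserving a side fixes the corner of that side. It preserves the orientation of $\O$, so it preserves every half-leaf at this corner. Hence it preserves every lozenge there, together with the opposite corner and its sides. Continuing along the chain, we find that it fixes $a_0$.

Suppose a nontrivial element fixes two points $p\neq q$. By (O2) it would fix a common point of $\Ws(p)$ and $\Wu(q)$, so by (O3) there is none. A leaf that meets a lozenge crosses one side at each of its corners. This gives (b) and the second half of (c). Finally, each lozenge of the chain is a component of the complement of the leaves through the corners, so distinct ones are disjoint.
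\end{proof}

\begin{definition}
An element $h\in\Gamma$ \emph{twists} a lozenge $L$ if $hc\in L$ and $c\in hL$ for one of the corners $c$ of $L$.
\end{definition}

In this case $L$ and $hL$ both contain the open rectangle with opposite vertices $c$ and $hc$.

\section{Sliding across a lozenge}\label{sec:sliding}

For a nontrivial $g\in\Gamma$, a \emph{$g$-line} is a continuous map $x:\R\to\Mt$ with $x(s+1)=gx(s)$. An isotopy of $M$ lifts to an isotopy of $\Mt$ that starts at the identity and commutes with $\Gamma$. Two $g$-lines are \emph{isotopic} if such a lift carries one to a reparametrization of the other.

Fix a connecting chain, with its element $g$. A \emph{section} of a stable side is a $g$-line that lies in the corresponding half-leaf of $\Mt$ and meets each of its orbits once. By Lemma \ref{lem:chain}(a), a section projects to a simple closed curve in $M$.

\begin{lemma}\label{lem:corner}
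Let $c$ be a corner of the chain. Any two sections of stable sides at $c$ are isotopic. If the stabilizer of $c$ is $\cyc$, they are also isotopic to the orbit $c$.
\end{lemma}

\begin{proof}
The flow is an isotopy, so we may push the sections forward until they project into a standard neighborhood $V$ of the periodic orbit under $c$. Topologically, $V$ is the mapping torus of a rotation of the disk, and the local stable half-leaves are annuli swept out by equally spaced radii.

Each section projects to an essential simple closed curve in one of these annuli. Slide it within the annulus to the curve of radius $1/2$. This extends to an ambient isotopy, since the annulus is bicollared. Now rotate all the disks simultaneously, damping the rotation near $\partial V$. This carries the lifted curve in one half-leaf of $c$ to the lifted curve in any other.

If the stabilizer of $c$ is $\cyc$, the monodromy fixes each radius. The curve of radius $1/2$ and the core of $V$ then bound an embedded annulus, along which we slide one onto the other.
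\end{proof}

Let $L$ be a lozenge of the chain, with corners $a$ and $b$. An unstable leaf that meets $L$ determines a strip of orbits in $\Mt$, running from the stable side at $a$ to the stable side at $b$. The strong unstable arcs that cross this strip are images of each other under the flow. Hence \emph{exactly one of them has length $1$}.

Parametrize the unstable leaves meeting $L$ by $s\in\R$, so that $g$ acts by $s\mapsto s+1$. Let $\sigma_s$ be the arc of length $1$ in the leaf $s$, oriented from the side at $a$ to the side at $b$. For $t\in[0,1]$, let
\[
H_t(s)=\text{the point of $\sigma_s$ at distance $t$ from its initial point.}
\]
Since length increases strictly along the flow, $\sigma_s$ depends continuously on $s$. Thus $H$ is a homotopy of $g$-lines, from a section $H_0$ of the stable side at $a$ to a section $H_1$ of the stable side at $b$. No arc $\sigma_s$ meets a singular orbit.

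\begin{lemma}\label{lem:headon}
If $H_t(s)=hH_t(s')$ for some $h\notin\cyc$, then $h$ twists $L$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:chain}(a), $H_0$ is disjoint from $hH_0$ and $H_1$ is disjoint from $hH_1$. So $0<t<1$. The arcs $\sigma_s$ and $h\sigma_{s'}$ lie in one strong unstable leaf, and share a point at distance $t$ from both of their initial points. If they had the same direction there, they would have the same initial point, which we have just excluded. So their directions are opposite.

Suppose that $t=1/2$. Then the two arcs coincide, with their endpoints exchanged. By (O3), $h$ exchanges $a$ and $b$. The lozenges $L$ and $hL$ overlap and share a corner, so they are equal. Now $h$ reverses the order of both families of leaves in $L$, and therefore fixes a point of $L$. But $h^2$ is nontrivial and preserves the sides of $L$. This contradicts parts (a) and (c) of Lemma \ref{lem:chain}.

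Suppose that $t<1/2$. Then the initial point of each arc lies in the interior of the other. Thus $\Ws(a)$ meets $hL$, and the stable side $E$ of $hL$ at $ha$ contains a point $p\in L$. Follow the stable leaf of $p$ through $L$ until it reaches $\Wu(b)$, at a point $q$.

If $q$ belonged to $E$, then $\Wu(b)$ would cross $hL$. It would then meet $\Ws(a)$, contrary to Lemma \ref{lem:chain}(b). Also $q\neq ha$, since $q$ is not periodic. So the segment from $p$ to $q$ leaves $E$ before reaching $q$, which means that it passes through $ha$ in its interior. Hence $ha\in L$. Exchanging the roles of $L$ and $hL$ gives $a\in hL$.

For $t>1/2$, the same argument applied to the terminal points gives $hb\in L$ and $b\in hL$.
\end{proof}

\begin{lemma}\label{lem:untwisted}
If $L$ is not twisted, then $H_0$ and $H_1$ are isotopic.
\end{lemma}

\begin{proof}
Each $H_t$ is injective, since distinct arcs $\sigma_s$ lie in distinct weak leaves. By Lemma \ref{lem:headon}, it projects to a simple closed curve in $M$.

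Fix $t$. For small $r$ and $z$, define $\Psi(s,r,z)$ by moving $H_t(s)$ a signed distance $r$ along its strong unstable leaf, in the direction of $\sigma_s$, and then flowing for time $z$. The map $\Psi$ is locally injective, and it descends to a map of a solid torus that is injective on the core. After shrinking, it parametrizes a neighborhood of the projection of $H_t$.

In these coordinates $H_{t+r}=\Psi(\cdot,r,0)$ is parallel to the core. So $H_{t'}$ is isotopic to $H_t$ for all $t'$ near $t$, and the lemma follows because $[0,1]$ is connected.
\end{proof}

\section{Crossing changes}\label{sec:crossings}

Let $g\in\Gamma$ be nontrivial. We say that $h$ is \emph{independent} of $g$ if $\cyc\cap h\cyc h^{-1}$ is trivial. An \emph{$h$-collision} of a homotopy $X$ of $g$-lines is a triple $(s,s',t)\in\R^2\times[0,1]$ with $X_t(s)=hX_t(s')$.

If $h$ is independent of $g$, the $h$-collisions form a compact set. Indeed, let $m$ and $m'$ be the integer parts of $s$ and $s'$. Then $g^{-m}hg^{m'}$ moves some point of the compact set $X([0,1]^2)$ into that set. Only finitely many elements of $\Gamma$ do so, and by independence each of them determines $(m,m')$.

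\begin{definition}
Let $h$ be independent of $g$, and let $x_0,x_1$ be $g$-lines such that each $x_i$ is disjoint from $hx_i$. Choose a homotopy $X$ of $g$-lines from $x_0$ to $x_1$. We define $\Delta_h(x_0,x_1)\in\Z$ as the algebraic intersection number of the map
\[
(s,s',t)\longmapsto\big(X_t(s),\,hX_t(s')\big)
\]
with the diagonal of $\Mt\times\Mt$.
\end{definition}

In a chart of $\Mt$ containing the points of collision, this is, up to sign, the degree at $0$ of $X_t(s)-hX_t(s')$. Since $\Mt$ is contractible, any two choices of $X$ are homotopic relative to their ends, through homotopies of $g$-lines. The compactness argument applies to this family as well, so $\Delta_h$ does not depend on $X$. It is additive under concatenation. It vanishes if some homotopy has no $h$-collision, and in particular \emph{it vanishes on isotopic $g$-lines}.

We return to the lozenge $L$ and the homotopy $H$ of Section \ref{sec:sliding}.

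\begin{lemma}\label{lem:degree}
If $h$ twists $L$, then $h$ is independent of $g$ and $\Delta_h(H_0,H_1)=\pm1$.
\end{lemma}

\begin{proof}
After reversing $t$ if necessary, we have $ha\in L$ and $a\in hL$. An element of $\cyc\cap h\cyc h^{-1}$ fixes the point $ha$ of $L$, so it is trivial by Lemma \ref{lem:chain}(c).

The unstable leaves that meet both $L$ and $hL$ form an open interval $J$, whose ends are $\Wu(a)$ and $\Wu(ha)$. Every $h$-collision takes place in one of these leaves. Each of them crosses
\[
\Ws(hb),\quad \Ws(a),\quad \Ws(ha),\quad \Ws(b)
\]
in this order. The segments from $\Ws(hb)$ to $\Ws(b)$ fill a rectangle. Give it coordinates $(u,v)$, where $v\in J$ is the unstable leaf, and $u$ is constant on stable leaves and increases in the order above.

Choose a compact arc in the weak stable leaf of $a$ in $\Mt$ that projects homeomorphically onto the segment from $a$ to $\Wu(ha)$. Let $z$ be the flow time, measured from the strong unstable leaves through this arc. Then $(u,v,z)$ are coordinates on the preimage of the rectangle, and $v$ and $z$ are constant on strong unstable arcs. In the leaf $v$, let $z_1(v)$ be the height of the arc of $H$, and $z_2(v)$ the height of the arc of $hH$.

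As $v$ tends to $\Wu(a)$, the height $z_2(v)$ has a finite limit, because $\Wu(a)$ meets $hL$. On the other hand, $z_1(v)\to-\infty$. To see this, fix $C$ and consider the orbit in which $v$ meets $\Ws(a)$. Its points of height at least $-C$ converge uniformly to the orbit $a$, since they lie in the stable leaf of $a$. But the $g$-line $H_0$ stays at a definite distance from $a$. In the same way, as $v$ tends to $\Wu(ha)$, the height $z_1(v)$ has a finite limit and $z_2(v)\to-\infty$. So $z_1-z_2:J\to\R$ is proper and has degree $\pm1$.

Use the leaves $v,v'\in J$ as parameters in place of $s,s'$. The difference $H_t-hH_t$ then takes the form
\[
(v,v',t)\longmapsto\big(F(v,v',t),\ v-v',\ z_1(v)-z_2(v')\big).
\]
By the order of the four stable leaves, $F$ is negative for $t=0$ and positive for $t=1$. We may therefore deform $F$ linearly to $t-1/2$. During the deformation the zeros avoid $t=0,1$, and they stay in the compact set where $v=v'$ and $z_1(v)=z_2(v)$. The degree of the resulting map is, up to sign, that of $z_1-z_2$.
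\end{proof}

The next lemma prevents cancellation between different lozenges.

\begin{lemma}\label{lem:once}
An element $h$ twists at most one lozenge of a connecting chain.
\end{lemma}

\begin{proof}
Suppose that $hc\in L$ and $c\in hL$, for a corner $c$ of $L$. The point $c$ is periodic and lies inside a lozenge, so the two leaves through it are nonsingular lines. Let $A^{\mathrm s}$ and $A^{\mathrm u}$ be the open half-planes bounded by $\Ws(c)$ and $\Wu(c)$ that do not contain $L$.

The half-plane $A^{\mathrm s}$ is the side of $\Ws(c)$ away from $hc$, and $hA^{\mathrm s}$ is the side of $\Ws(hc)$ away from $c$. Hence they are disjoint, and likewise $A^{\mathrm u}\cap hA^{\mathrm u}=\emptyset$. Let $D$ be the open quadrant at $c$ that contains $L$. Then $D\cap hD$ is the open rectangle with vertices $c$ and $hc$, which lies in $L$.

Let $L'$ be another lozenge of the chain. By Lemma \ref{lem:chain}(b), it lies in $A^{\mathrm s}$, in $A^{\mathrm u}$ or in $D$. In the first two cases it is disjoint from $hL'$. In the third case $L'\cap hL'\subset L$, so this intersection is empty by Lemma \ref{lem:chain}(c). Thus $h$ does not twist $L'$.
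\end{proof}

\section{Isotopy of periodic orbits}\label{sec:isotopy}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $L_1,\dots,L_m$ be a connecting chain for $\alpha$ and $\beta$. Parametrize its ends $a_0$ and $a_m$ as $g$-lines. Let $H^i$ be the homotopy of Section \ref{sec:sliding} across $L_i$, from the side at $a_{i-1}$ to the side at $a_i$. By Lemma \ref{lem:corner}, the following pairs are isotopic:
\[
a_0\text{ and }H^1_0,\qquad H^i_1\text{ and }H^{i+1}_0,\qquad H^m_1\text{ and }a_m .
\]
If no lozenge is twisted, Lemma \ref{lem:untwisted} supplies the missing isotopies, and $\alpha$ is isotopic to $\beta$.

Conversely, suppose that $\alpha$ is isotopic to $\beta$. Choose a lift of $\alpha$ and a generator $g$ of its stabilizer. The lifted isotopy carries it to a lift of $\beta$ with the same stabilizer. Theorem \ref{thm:fenley} gives a connecting chain between these two lifts, whose ends $a_0$ and $a_m$ are isotopic $g$-lines.

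Assume that some $h$ twists $L_i$. By Lemma \ref{lem:degree}, $h$ is independent of $g$ and $\Delta_h(H^i_0,H^i_1)=\pm1$. By Lemmas \ref{lem:once} and \ref{lem:headon}, the homotopies $H^j$ with $j\neq i$ have no $h$-collision. The isotopies at the corners have none either. Adding up, $\Delta_h(a_0,a_m)=\pm1$, which is impossible for isotopic $g$-lines.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orientable}]
Suppose that $h$ twists a lozenge $L$ at a corner $c$. Direct the unstable segments of $L$ away from $\Ws(c)$. Their images under $h$ are directed away from $\Ws(hc)$. On the rectangle with vertices $c$ and $hc$ these two directions are opposite. So the unstable foliation has no $\Gamma$-invariant orientation. When the foliations are orientable there are thus no twisted lozenges, and Theorem \ref{thm:criterion} applies to any connecting chain.
\end{proof}

\section{The orbits of two flows}\label{sec:two}

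We first recall what is known about flows whose orbits have the same homotopy classes.

A \emph{scalloped region} is an open subset $I\times J$ of $\O$, with vertical stable leaves and horizontal unstable leaves, that is divided into lozenges in two ways. It is divided into \emph{columns} $I_k\times J$ and into \emph{rows} $I\times J_k$, where $k\in\Z$ and the $I_k$, $J_k$ are relatively compact subintervals. The intersection of two distinct scalloped regions lies in a single lozenge of each \cite[Section 2.1]{BFeM}. A transverse torus is \emph{scalloped} if its lifts project onto scalloped regions.

A Birkhoff annulus is bounded by periodic orbits and is transverse to the flow in its interior. A Seifert piece whose fiber is homotopic to a periodic orbit has a \emph{spine}, which is a finite union of Birkhoff annuli bounded by fibers \cite{BbF}.

\begin{theorem}[{\cite[Theorem 1.1 and Sections 2--3]{BFeM}}, building on \cite{BFrM}]\label{thm:flip}
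Let $\phi$ and $\phi'$ be Anosov flows on $M$, with $\phi$ transitive, whose periodic orbits represent the same unoriented free homotopy classes. Suppose they are not isotopically equivalent. Then, after replacing $\phi'$ by an isotopically equivalent flow, there is a Seifert piece $P$ of the JSJ decomposition with the following properties.
\begin{enumerate}
\item The tori of $\partial P$ are transverse to both flows, are crossed by them in the same direction, and are scalloped for both.
\item The flows have the same spine $Z\subset P$, and $P\setminus Z$ is a collar of $\partial P$. They run along the periodic orbits of $Z$ in opposite directions.
\end{enumerate}
\end{theorem}

In the language of \cite{BFeM}, $\phi'$ is obtained from $\phi$ by periodic Seifert flips, and $P$ is one of the flipped pieces. We have listed only the features of a flip that we need. For the rest of this section, $\phi$, $\phi'$ and $P$ are as in Theorem \ref{thm:flip}.

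We call the lifts of the tori of $\partial P$ \emph{walls}, and the closures of their complementary components \emph{chambers}. Walls and chambers are contractible, and they are dual to a tree. An orbit of either flow crosses each wall at most once, so each wall projects homeomorphically onto its scalloped region. Distinct walls have distinct regions, because no component of $M$ cut along $\partial P$ is a product.

\begin{lemma}\label{lem:compact}
Fix one of the two flows. The orbits that cross three given walls in a given order meet the middle wall in a relatively compact set. Consequently, the orbits that cross four given walls in order form a relatively compact subset of the intersection of the regions of the middle two.
\end{lemma}

\begin{proof}
Let $U$, $U'$, $U''$ be the regions of the three walls. An orbit that has crossed a wall eventually stays at a definite distance beyond it, and so every orbit in its weak stable leaf also ends up beyond that wall. It follows that $U'\cap U''$ is a union of stable leaves of $U'$. It lies in a single lozenge of $U'$, which must therefore be a column. In the same way, $U\cap U'$ lies in a row of $U'$. The intersection of a row and a column is relatively compact in $U'$. For the second statement, apply the first to each consecutive triple of walls.
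\end{proof}

Fix a chamber $\Pt$ over $P$, and let $f$ be the deck transformation given by a regular fiber. It preserves each wall of $\Pt$, and each strip in $\Pt$ that lifts an annulus of $Z$. Fix such a strip $S$, bounded by orbits $a$ and $a'$. Let $\Pi_{-1}$ and $\Pi_1$ be the incoming and outgoing walls whose collars are adjacent to $S$.

For either flow, the picture is as follows \cite{BbF,BFeM}. The interior of $S$ projects onto a lozenge $L$ with corners $a$ and $a'$. This lozenge is a column of the region of $\Pi_{-1}$ and a row of the region of $\Pi_1$, and it is the intersection of these two regions. Its orbits cross $\Pt$ inside the contractible set $\Omega$ formed by the interior of $S$ and the two adjacent collars. The two corners of a lozenge are translated by $f$ in opposite directions. By Theorem \ref{thm:flip}(2), we can name them so that
\begin{equation}\label{eq:directions}
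\text{$f$ translates $a$ forwards for $\phi$, and $a'$ forwards for $\phi'$.}
\end{equation}

Since $\phi$ is transitive, its lozenge $L$ contains a periodic point $p$. Let
\[
\dots,\Pi_{-3},\Pi_{-2},\Pi_{-1},\Pi_1,\Pi_2,\Pi_3,\dots
\]
be the walls crossed by $p$. Let $Q_-$ be the chamber between $\Pi_{-2}$ and $\Pi_{-1}$, and $Q_+$ the chamber between $\Pi_1$ and $\Pi_2$. For $n\geq0$, we say that an orbit of either flow has \emph{type $n$} if it crosses
\[
f^{-n}\Pi_{-3},\quad f^{-n}\Pi_{-2},\quad \Pi_{-1},\quad \Pi_1,\quad f^n\Pi_2,\quad f^n\Pi_3 .
\]
This is an open condition. For $\phi$, it is satisfied by the point $\Wu(f^{-n}p)\cap\Ws(f^np)$ of $L$, which is asymptotic to $f^{-n}p$ in the past and to $f^np$ in the future. For $n\geq1$ we have $f^n\Pi_2\neq\Pi_2$. Otherwise the orbits crossing $\Pi_{-1},\Pi_1,\Pi_2$ would meet $\Pi_1$ in a nonempty $f^n$-invariant set, contrary to Lemma \ref{lem:compact}. Likewise $f^{-n}\Pi_{-2}\neq\Pi_{-2}$.

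By Lemma \ref{lem:compact}, there is a compact set $K_0\subset Q_-\cup\Omega\cup Q_+$ with the following properties, for both flows and all $n$. An orbit of type $n$ meets $Q_-$ inside $f^{-n}K_0$ and meets $Q_+$ inside $f^nK_0$. An orbit of type $0$ meets $\Pt$ inside $K_0$.

The walls and the sets $Q_-$, $\Omega$, $Q_+$ are contractible. So there is a compact set $K_1\supset K_0$, disjoint from $a\cup a'$, with two further properties. Any two points of $K_0$ on the same wall $\Pi_i$, for $|i|\leq2$, are joined by a path in $K_1\cap\Pi_i$. Any loop formed by two such paths and two arcs crossing one of $Q_-$, $\Omega$, $Q_+$ inside $K_0$ bounds a singular disk in $K_1$, in the same chamber.

Choose $f$-invariant standard neighborhoods $N$ of $a$ for $\phi$, and $N'$ of $a'$ for $\phi'$, inside $\Pt$ and disjoint from $K_1$.

\begin{lemma}\label{lem:hug}
There is a compact set $K_2$ such that the following holds for all large $n$. The arc in $\Pt$ of a $\phi$-orbit of type $n$ consists of three consecutive pieces, contained in $f^{-n}K_2$, in $N$ and in $f^nK_2$. The same holds for $\phi'$, with $N'$ in place of $N$.
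\end{lemma}

\begin{proof}
By \eqref{eq:directions} it is enough to treat $\phi$. Give $L$ the coordinates of Definition \ref{def:lozenge}, with $a$ at the origin. Since $f$ translates $a$ forwards, it contracts the horizontal coordinate towards $0$.

Let $y$ have type $n$. It crosses $\Pi_1$ in $f^nK_0$. As $L$ is a row of the region of $\Pi_1$, the horizontal coordinates of $K_0\cap\Pi_1$ lie in a compact subinterval of $(0,1)$. So the horizontal coordinate of $f^ny$ tends to $0$ as $n\to\infty$, uniformly in $y$.

The orbit $f^ny$ crosses $\Pi_{-1}$ in $K_0$. It therefore enters $\Pt$ close to the compact set in which $K_0\cap\Pi_{-1}$ meets the stable side of $L$ at $a$. After a bounded time it reaches $N$, close to the local stable leaf of $a$. This gives the first piece.

The orbit $y$ then stays in $N$ until it leaves close to the unstable side of $L$ at $a$. The points at which this side leaves $N$ form a compact set modulo $f$, and their orbits cross $\Pi_1$. So $y$ reaches $\Pi_1$ after a further bounded time. It does so in $f^nK_0$, which locates the last piece.
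\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
Isotopically equivalent flows clearly have the same knot types. Suppose that $\phi$ and $\phi'$ have the same knot types but are not isotopically equivalent. Then Theorem \ref{thm:flip} applies, and we keep the notation above. We will find a periodic orbit of $\phi$ that is not isotopic to any periodic orbit of $\phi'$.

Fix a large $n$, depending only on the compact sets chosen above. By transitivity and the closing lemma, $\phi$ has a periodic orbit $\gamma$ with a lift $x$ of type $0$ and a lift $y=hx$ of type $n$. We can arrange that the arcs of $x$ and $y$ between the first and last of their six walls project to disjoint arcs of $\gamma$. Let $g$ generate the stabilizer of $x$.

The walls crossed by $x$ form the axis of $g$ in the dual tree, and those crossed by $y$ form the axis of $hgh^{-1}$. These axes share exactly the chambers $Q_-$, $\Pt$ and $Q_+$. In particular, $h$ is independent of $g$.

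Assume that $\gamma$ is isotopic to a periodic orbit of $\phi'$. The isotopy carries $x$ to a $g$-line $x'$, which is an orbit of the lift of $\phi'$, and
\begin{equation}\label{eq:zero}
\Delta_h(x,x')=0 .
\end{equation}
The orbit $x'$ is $g$-invariant and crosses no wall twice, so it also follows the axis of $g$. Hence $x'$ has type $0$, and $y'=hx'$ has type $n$.

We now compute $\Delta_h(x,x')$ with a different homotopy. Reparametrize $x'$ so that it crosses each wall at the same parameter as $x$. In each wall of the axis, join the two crossing points by a path. In each chamber of the axis, fill the resulting loop by a square whose interior avoids the walls. Making these choices $g$-equivariantly gives a homotopy $X$ from $x$ to $x'$.

The two arcs of $\gamma$ chosen above are disjoint, so we may prescribe the choices along them independently. We require the following in the three common chambers.
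\begin{itemize}
\item $X$ lies in $K_1$, and moves only for $t\leq1/2$.
\item $hX$ moves only for $t\geq1/2$. Its paths and square in $Q_-$ lie in $f^{-n}K_1$, and those in $Q_+$ lie in $f^nK_1$.
\end{itemize}
All $h$-collisions take place in these three chambers. For large $n$ there are none in $Q_-$ or $Q_+$. In $\Pt$ there are none for $t\leq 1/2$, since $y\cap\Pt$ avoids $K_1$ by Lemma \ref{lem:hug}.

For $t\geq1/2$, the arc $x'\cap\Pt$ is stationary while $hX$ sweeps out a square in $\Pt$. So $\Delta_h(x,x')$ is, up to sign, the intersection number of this square with $x'$. Since $\Pt$ is contractible, that number depends only on the homology class of the boundary loop $\omega$ in $\Pt\setminus x'$.

By Lemma \ref{lem:hug}, $\omega$ consists of four arcs. They lie, in order, in
\[
f^{-n}(K_1\cup K_2),\qquad N,\qquad f^n(K_1\cup K_2),\qquad N'.
\]
Let $\tau$ be an arc crossing $S$ from $a$ to $a'$, and let $S_n\subset S$ be the rectangle between $f^{-n}\tau$ and $f^n\tau$. Retract $N$ onto $a$ and $N'$ onto $a'$, and straighten the other two arcs. This homotopes $\omega$ to $\partial S_n$ inside $f^{-n}K_3\cup N\cup N'\cup f^nK_3$, where $K_3$ is compact and independent of $n$.

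For large $n$, this set misses $K_1$, and hence misses $x'\cap\Pt$. Also $x'$ crosses $S$ exactly once, transversely, at a point of $S_n$. Therefore $\Delta_h(x,x')=\pm1$, contradicting \eqref{eq:zero}.
\end{proof}

\section{A homotopy class with infinitely many knot types}\label{sec:example}

Let $\phi$ be a skewed $\R$-covered Anosov flow. By \cite{Bar,Fe94}, it is transitive, and its orbit space is the strip $\{(u,v):|u-v|<1\}$ with the vertical and horizontal foliations. The lozenges are the sets
\[
L(p)=(u,v+1)\times(v,u+1),\qquad p=(u,v).
\]
The corners of $L(p)$ are $p$ and $\eta(p)=(v+1,u+1)$. These formulas give $\eta L(p)=L(\eta p)$, and they show that $q\in L(p)$ if and only if $p\in L(\eta^{-1}q)$.

Suppose the foliations are not orientable. The subgroup $\Gamma^+$ preserving their orientations has index two and commutes with $\eta$. An element $h\notin\Gamma^+$ satisfies $h\eta=\eta^{-1}h$ and $hL(p)=L(\eta^{-1}hp)$. It follows that
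\begin{equation}\label{eq:skew}
\text{if $h\notin\Gamma^+$ sends a corner of a lozenge $L$ into $L$, then $h$ twists $L$.}
\end{equation}

\begin{proposition}\label{prop:skew}
Let $\phi$ be a skewed $\R$-covered Anosov flow with non-orientable foliations on a closed orientable hyperbolic 3-manifold. Then $\phi$ has infinitely many freely homotopic periodic orbits, none of which is isotopic to any other periodic orbit.
\end{proposition}

\begin{proof}
There is a compact set $C\subset\O$ with $\Gamma^+C=\O$. An open set with compact closure in $L(p)$ also lies in $L(p')$ for all $p'$ near $p$. So there are finitely many nonempty open sets such that every lozenge contains a $\Gamma^+$-translate of one of them.

The lifted flow on $\Mt/\Gamma^+$ is transitive. By the closing lemma, there is a periodic point whose $\Gamma^+$-orbit meets all these open sets, and hence every lozenge. Let $a_0$ be its image under an element outside $\Gamma^+$. Then every lozenge contains a point $ha_0$ with $h\notin\Gamma^+$.

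Put $a_i=\eta^ia_0$ for $i\in\Z$. Given $i$, choose $h\notin\Gamma^+$ with $ha_0\in L(a_{2i})$. Then
\[
ha_i=\eta^{-i}ha_0\in L(a_i),
\]
so $L(a_i)$ is twisted by \eqref{eq:skew}. The only lozenges with corner $a_i$ are $L(a_{i-1})$ and $L(a_i)$, and both are twisted. By Theorem \ref{thm:criterion}, the periodic orbit under $a_i$ is not isotopic to any other periodic orbit.

The points $a_i$ all have the same stabilizer $\cyc$ in $\Gamma^+$. The elements of $\Gamma$ that take some $a_i$ to some $a_j$ form a group that normalizes $\cyc$ and acts on the indices by isometries of $\Z$. Since $M$ is hyperbolic, $\cyc$ has finite index in this group. So the action on $\Z$ is trivial or is generated by one reflection. Hence all but at most one of the $a_i$ have stabilizer $\cyc$ in $\Gamma$, and they project to infinitely many distinct, freely homotopic orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
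Let $\Sigma$ be a closed non-orientable hyperbolic surface. Its unit tangent bundle is orientable. The foliations of the geodesic flow are not, because the leaves of an orbit over a one-sided geodesic are M\"obius bands.

Let $\gamma$ be an orbit over a two-sided filling geodesic. Its complement is hyperbolic, by \cite[Theorem 1.2 and Remark 4.6]{FPS}. By Thurston's Dehn filling theorem \cite{Th}, Goodman--Fried surgery on $\gamma$ of sufficiently large order, with either sign, gives an Anosov flow on a closed orientable hyperbolic manifold. The M\"obius bands survive, so the foliations are still non-orientable.

The surgery lifts to two surgeries on the geodesic flow of the orientable double cover of $\Sigma$. They have the same sign, since the deck transformation preserves the orientation of the unit tangent bundle. By a theorem of Fenley \cite{Fe94} (see also \cite{BI}), for one of the two signs such surgeries always give an $\R$-covered flow. Choose this sign. The resulting flow is not a suspension, so it is skewed, and Proposition \ref{prop:skew} applies.
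\end{proof}

For the geodesic flow itself, the criterion can be read off the surface.

\begin{example}
Let $\alpha$ and $\alpha^*$ be the two orbits over a two-sided closed geodesic of $\Sigma$. Choose a lift $a_0$ of $\alpha$, and let $\ell\subset\mathbb H^2$ be the corresponding axis. The points $a_i=\eta^ia_0$ project alternately to $\alpha$ and $\alpha^*$. Each $L(a_i)$ projects onto the set of oriented geodesics that cross $\ell$ in one of the two directions.

If some $L(a_i)$ is twisted, then an orientation-reversing element of $\pi_1(\Sigma)$ moves $\ell$ to a line crossing $\ell$. Conversely, given such an element and any $i$, one of its lifts to $\Gamma$ sends $a_i$ or $a_{i+1}$ into $L(a_i)$. Then every $L(a_i)$ is twisted, by \eqref{eq:skew}. Thus $\alpha$ and $\alpha^*$ are isotopic if and only if no self-intersection cuts the geodesic into two one-sided loops.
\end{example}

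\end{document}
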